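# Infinitely many nearly Kähler structures on the 6-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** A nearly Kähler 6-manifold is the cross-section of a Riemannian cone with a parallel $G_2$ structure. We prove that $S^6$ carries infinitely many nearly Kähler structures, with volumes tending to zero. The same holds for $S^2\times S^4$, and there are simply connected examples with $b_3=0$ and any prescribed $b_2$. We obtain them by collapsing a circle in the homogeneous $S^3\times S^3$ and gluing in Taub–NUT and Atiyah–Hitchin spaces along surfaces.

## 1. Introduction

A *nearly Kähler structure* on a 6-manifold is an $SU(3)$ structure $(\omega,\Omega)$ with
$$d\omega=3\operatorname{Re}\Omega,\qquad d\operatorname{Im}\Omega=-2\omega^2. \tag{1.1}$$
These equations say that the cone over the manifold has a parallel $G_2$ structure, or equivalently that the manifold has a real Killing spinor [Bä]. The metric satisfies $\operatorname{Ric}=5g$, so its scale is fixed and its volume is an invariant.

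The oldest example is the round $S^6$. The other simply connected homogeneous examples are $S^3\times S^3$, $\mathbb{CP}^3$ and the flag manifold [WG]. Foscolo–Haskins [FH] found one further structure on each of $S^6$ and $S^3\times S^3$, and conjectured that cohomogeneity one yields no others. To our knowledge these six are still the only simply connected compact examples in the literature, *cf.* [FHN2].

Two natural ways of looking for more run into obstructions. The first is to deform a known example. Infinitesimal deformations were described by Moroianu–Nagy–Semmelmann [MNS2]. There are none on $S^3\times S^3$ and $\mathbb{CP}^3$ [MS], and Foscolo [F1] proved that those of the flag manifold do not integrate. The second is to smooth conical singularities, for which Schiemanowski [Sc] found topological obstructions. Here we use the infinitesimal rigidity of $S^3\times S^3$ as the input for an existence theorem.

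**Theorem.** *Let $v_0=32\pi^4/(81\sqrt3)$, the volume of the homogeneous nearly Kähler $S^3\times S^3$.*

1. *For every large integer $N$, the sphere $S^6$ has a nearly Kähler structure of volume $(1+o(1))\,v_0/2N$. In particular it has infinitely many pairwise non-isometric ones.*
2. *For every large $N$, the manifold $S^2\times S^4$ has a nearly Kähler structure of volume $(1+o(1))\,v_0/N$.*
3. *For every $b\ge0$ there are infinitely many pairwise non-isometric compact simply connected nearly Kähler manifolds with $b_2=b$ and $b_3=0$.*

Thus there are infinitely many cones with holonomy $G_2$ homeomorphic to $\mathbb R^7$. Böhm [Bö] constructed a non-collapsing sequence of Einstein metrics on $S^6$. The metrics above collapse and carry Killing spinors. We do not settle whether a compact nearly Kähler metric can vary in a non-trivial continuous family.

We view $S^3\times S^3$ as a circle bundle over $B=S^3\times S^2$ and divide the circle by $\mathbb Z_N$. We then let the short circle shrink to zero over two explicit 2-spheres in $B$, with the Taub–NUT metric as transverse model. This produces $S^2\times S^4$. An involution of $B$ exchanges the two spheres and fixes a torus. Dividing by it, and inserting the double cover of the Atiyah–Hitchin manifold along the torus, produces $S^6$.

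In physics these local models describe the lifts of D6-branes and orientifold planes to M-theory [Se], [Gu]. They were glued at points by Foscolo [F2] on the K3 surface and by Schroers–Singer [SS]. Circle collapse without singular fibres was used in $G_2$ geometry by Foscolo–Haskins–Nordström [FHN1], and bundles of Eguchi–Hanson spaces were glued along submanifolds by Joyce–Karigiannis [JK].

The analysis adapts Joyce's existence argument for torsion-free $G_2$ structures [J] to homogeneous forms on a cone. As in [F1], we add unknowns to the equations and remove them afterwards by a Bianchi identity. The linear problem is then controlled by eigenvalues of $d^*d$. These depend continuously on the metric in $C^0$, so a rather rough approximate solution suffices.

Section 2 proves the general perturbation theorem. Section 3 collects what we need about $S^3\times S^3$. Section 4 constructs the approximate solutions and Section 5 controls their spectrum. In Section 6 we identify the manifolds and prove the Theorem.

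## 2. Approximate nearly Kähler structures

In this section $M$ is any closed connected oriented 6-manifold.

### 2.1. Homogeneous forms

Let $t$ be the coordinate on $\mathbb R_+$ and put $\tau=dt/t$. Let $\mathcal A^k$ be the space of dilation invariant $k$-forms on $\mathbb R_+\times M$. We write them as $u=\tau\wedge u'+u''$, with $u',u''$ forms on $M$. Then $d(t^wu)=t^wd_wu$, where $d_w=d+w\,\tau\wedge$. If $w\neq0$ and $d_wu=0$, then $u=d_w(u'/w)$.

A positive $\varphi\in\mathcal A^3$ determines a metric $g_\varphi$ and a 4-form $\Theta(\varphi)=*_\varphi\varphi$. A nearly Kähler structure gives
$$\varphi=\tau\wedge\omega+\operatorname{Re}\Omega,\qquad\Theta(\varphi)=\tfrac12\omega^2-\tau\wedge\operatorname{Im}\Omega,\qquad d_3\varphi=0=d_4\Theta(\varphi).$$

We use three standard facts [Br], [J, Chapter 10]. The derivative of $\Theta$ has the form
$$D\Theta_\varphi(\xi)=-*_\varphi\xi+f(\xi)\,\Theta(\varphi)+\alpha(\xi)\wedge\varphi, \tag{2.1}$$
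where the function $f(\xi)$ and the 1-form $\alpha(\xi)$ are pointwise linear in $\xi$. If a 2-form is decomposed into types as $F=v\lrcorner\varphi+F_{14}$, then
$$F\wedge\varphi=2v^\flat\wedge\Theta(\varphi)-*_\varphi F_{14},\qquad F\wedge\Theta(\varphi)=3*_\varphi v^\flat. \tag{2.2}$$
Finally, if $d_3\varphi=0$ then $d_4\Theta(\varphi)$ has type $\Lambda^5_{14}$.

The next lemma is essentially known from Einstein–Weyl geometry [Ga], [IPP]. We give a direct proof.

**Lemma 2.3.** *Suppose that $\varphi\in\mathcal A^3$ is positive, of class $C^4$, and $d_3\varphi=0=d_4\Theta(\varphi)$. Then $M$ has a nearly Kähler structure. If $|g_\varphi-\tau^2-g|\le\eta$ for a metric $g$ on $M$ and a small $\eta$, its volume is $(1+O(\eta))\operatorname{Vol}(g)$.*

*Proof.* The metric $t^2g_\varphi$ is Ricci-flat, hence smooth in harmonic coordinates. Its completion adds one point at $t=0$. The distance $\varrho$ from this point is homogeneous of degree one.

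Laplacian comparison along minimising geodesics from the vertex gives $\operatorname{div}(\varrho^{-6}\nabla\varrho)\le0$ as a distribution. The form $\varrho^{-6}*d\varrho$ is dilation invariant, so it descends to the closed manifold $(\mathbb R_+/2^{\mathbb Z})\times M$. By Stokes' theorem equality holds. Thus $\varrho^{-5}$ is harmonic and $\varrho$ is smooth. Bochner's formula now gives $\nabla^2(\varrho^2/2)=t^2g_\varphi$.

So the metric is a cone over $\{\varrho=1\}$, which is nearly Kähler and diffeomorphic to $M$. Its volume is $7\operatorname{Vol}\{\varrho\le1\}$, and under the last hypothesis $\varrho/t=1+O(\eta)$. ∎

### 2.2. The linear problem

Fix a metric $g$ on $M$ and a compact group $G$ of orientation preserving isometries. We write $\|\cdot\|$ for the $L^2$ norm with respect to the Riemannian measure normalised to have mass one.

**Definition 2.4.** The triple $(M,g,G)$ has *gap* $c\in(0,1)$ if, on $G$-invariant forms and counting multiplicities, $d^*d$ has

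- at most one eigenvalue in $[0,c]$ on functions;
- no eigenvalue in $[4-c,4+c]$ on 1-forms;
- at most one eigenvalue in $[12-c,12+c]$ on 2-forms.

A $G$-invariant pair $(\varphi,\psi)\in\mathcal A^3\times\mathcal A^4$ is *$\eta$-admissible* if $d_3\varphi=0=d_4\psi$, the form $\varphi$ is positive with orientation $\tau\wedge\operatorname{vol}_g$, and $|g_\varphi-\tau^2-g|+|\Theta(\varphi)-\psi|\le\eta$.

**Lemma 2.5.** *There are $\eta_0,C>0$ depending only on $c$ such that the following hold whenever $(M,g,G)$ has gap $c$ and $(\varphi,\psi)$ is $\eta$-admissible with $\eta\le\eta_0$. Here $\zeta$ denotes a $d_4$-closed form of the appropriate degree.*

1. *On $G$-invariant $L^2$ forms, the map $(\xi,\zeta,s)\mapsto *_\varphi\xi+\zeta+s\psi''\in\mathcal A^4$, defined for $d_3\xi=0$ and $s\in\mathbb R$, has a right inverse of norm at most $C$.*
2. *For $\beta\in\Omega^2(M)$ and $\zeta$, not necessarily invariant,*
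$$\|d_3\beta\|+\|\zeta\|\le C\big(\|*_\varphi d_3\beta+\zeta\|+\operatorname{dist}_{L^2}(\beta,\ker d)\big).$$
3. *For invariant $a\in\Omega^1(M)$ and $\zeta$, we have $\|d_1a\|\le C\|*_\varphi d_1a+\zeta\|$.*

*Proof.* The statements are stable under perturbations of small operator norm. We may therefore replace $*_\varphi$ by the Hodge star of $\tau^2+g$. For $a\in\Omega^k(M)$ we then have $*d_pa=p*_ga+(-1)^{k+1}\tau\wedge*_gda$. Hence $e-*d_pa$ is $d_q$-closed if and only if, for all $b\in\Omega^k(M)$,
$$pq\langle a,b\rangle-\langle da,db\rangle=\frac1{\operatorname{Vol}(g)}\int_M q\,b\wedge e''+(-1)^k\,db\wedge e'. \tag{2.6}$$
The right side is at most $C\|e\|(\|b\|+\|db\|)$.

Part 3 follows from the spectral theorem, with $pq=4$. For part 2 we have $pq=12$, and we take $b$ to be the coexact part of $\beta$ minus its closed part.

For part 1, first apply (2.6) to $a=\varphi'/3$ and $e=*\varphi-\psi=O(\eta)$. Since $\|\varphi'\|^2=3+O(\eta)$, there is an eigenvalue in $[12-c,12+c]$, and its unit eigenform $\beta_0$ can be chosen with $\|\varphi'-\sqrt3\beta_0\|=O(\eta)$. As $\psi''=*_g\varphi'+O(\eta)$, the right side of (2.6) for $e=\psi''$ and $b=\beta_0$ is $4\sqrt3+O(\eta)$.

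Given $e$, we can thus choose $s=O(\|e\|)$ so that the functional associated with $e-s\psi''$ vanishes on $\beta_0$. On the orthogonal complement of $\beta_0$ the left side of (2.6) is uniformly non-degenerate. We solve there for $a$ and put $\xi=d_3a$. ∎

### 2.3. Deformation to an exact solution

**Lemma 2.7.** *After decreasing $\eta_0$, the following holds in the setting of Lemma 2.5. If*
$$\Theta(\varphi)=(1+f)\psi+\alpha\wedge\varphi+s\psi''$$
*for invariant $f\in\mathcal A^0$, $\alpha\in\mathcal A^1$ and a constant $s$, then $d_4\Theta(\varphi)=0$.*

*Proof.* Put $A=df+4s\tau$, $F=d_1\alpha=v\lrcorner\varphi+F_{14}$ and $n=\|A\|+\|F\|$. Then
$$d_4\Theta(\varphi)=A\wedge\psi+F\wedge\varphi.$$
This form has type $\Lambda^5_{14}$, so (2.2) gives $\|A+2v^\flat\|\le C\eta n$. Hence $\|F\wedge\psi+\frac32*A\|\le C\eta n$.

The form $F\wedge\psi$ is $d_5$-closed, so it equals $\tau\wedge z+\frac15dz$ for a 5-form $z$. Comparing components,
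$$\|z-\tfrac32*_gdf\|+\|dz+30s\operatorname{vol}_g\|\le C\eta n.$$
Integrating $dz$ gives $|s|\le C\eta n$, and then $\|dz\|\le C\eta n$. Let $\bar f$ be the mean of $f$. The identity $\int df\wedge z=-\int(f-\bar f)\,dz$ and the gap on functions give $\|df\|\le C\eta n$.

Thus $\|A\|+\|v\|\le C\eta n$, and (2.2) gives $\|*_\varphi F+F\wedge\varphi\|\le C\eta n$. Now $F=d_1F'$ and $F\wedge\varphi$ is $d_4$-closed, so Lemma 2.5(3) yields $\|F\|\le C\eta n$. For small $\eta$ we conclude that $n=0$. ∎

Given a finite set $\mathcal W$ of vector fields spanning $TM$, put
$$\|u\|_{\mathcal W}=\sum_{W\in\mathcal W}\sum_{j=0}^8\|\mathcal L_W^ju\|.$$
This norm defines the Sobolev space $L^2_8\subset C^4$, because $\sum W^{16}$ is elliptic.

**Proposition 2.8.** *Consider a sequence of data, indexed by $\epsilon\to0$. Each consists of a triple $(M,g,G)$ with a fixed gap $c$, a set $\mathcal W$ of bounded cardinality, smooth invariant forms $\varphi,\psi,f_0,\alpha_0$ and a constant $s_0$. Assume, with $C$ independent of $\epsilon$, for all $W\in\mathcal W$ and $0\le j\le8$:*

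- (a) *$d_3\varphi=0=d_4\psi$, the form $\varphi$ is positive and correctly oriented, and $|g_\varphi-\tau^2-g|\le\eta_0/2$;*
- (b) *$|W|+|\mathcal L_W^j\varphi|+|\mathcal L_W^j\psi|\le C$, and $\sup|u|\le C\epsilon^{-3/2}\|u\|_{\mathcal W}$ for all forms $u$;*
- (c) *$|\mathcal L_W^jf_0|+|\mathcal L_W^j\alpha_0|+|s_0|\to0$ uniformly;*
- (d) *$E=\Theta(\varphi)-(1+f_0)\psi-\alpha_0\wedge\varphi-s_0\psi''$ satisfies $\|E\|_{\mathcal W}=o(\epsilon^{3/2})$.*

*Then for small $\epsilon$ there is an invariant $\xi$ with $\sup|\xi|=o(1)$ such that $\varphi+\xi$ satisfies the hypotheses of Lemma 2.3.*

*Proof.* The pair $(\varphi,\psi)$ is eventually $\eta_0$-admissible. We first show that the right inverse of Lemma 2.5(1) is uniformly bounded for $\|\cdot\|_{\mathcal W}$.

Suppose $*_\varphi\xi+\zeta+s\psi''=e$, with $e$ smooth and $\xi=d_3\beta$. Then $\xi$ is smooth, since $d_3\xi=0$ and $d_4*_\varphi\xi$ is smooth. Apply $\mathcal L_W^j$ to the equation and use Lemma 2.5(2). The commutators with $*_\varphi$ involve only $\mathcal L_W^i\xi$ for $i<j$, with bounded coefficients. Cartan's formula gives
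$$\operatorname{dist}(\mathcal L_W^j\beta,\ker d)\le\|W\lrcorner\, d\mathcal L_W^{j-1}\beta\|\le C\|\mathcal L_W^{j-1}\xi\|.$$
The bound follows by induction on $j$.

With $f=f(\xi)$ and $\alpha=\alpha(\xi)$ as in (2.1), we now solve
$$\Theta(\varphi+\xi)=(1+f_0+f)(\psi+\zeta)+(\alpha_0+\alpha)\wedge(\varphi+\xi)+(s_0+s)(\psi+\zeta)''.$$
Let $\mathcal Q$ be the quadratic remainder of $\Theta$. The equation reads
$$*_\varphi\xi+\zeta+s\psi''=E+\mathcal Q(\xi)+f\,(\Theta(\varphi)-\psi)-(f_0+f)\zeta-(\alpha_0+\alpha)\wedge\xi-(s_0+s)\zeta''.$$

Since $\mathcal L_Wg_\varphi$ is bounded, integration by parts along $W$ gives the Gagliardo–Nirenberg inequalities
$$\|\mathcal L_W^ju\|_{L^{16/j}}\le C(\sup|u|)^{1-j/8}\|u\|_{\mathcal W}^{j/8}$$
with uniform constants. By (b), it follows that $\|u\otimes v\|_{\mathcal W}\le C\epsilon^{-3/2}\|u\|_{\mathcal W}\|v\|_{\mathcal W}$. It also follows that $\mathcal Q$ has Lipschitz constant $o(1)$ on balls of radius $o(\epsilon^{3/2})$.

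By (c) and (d), the whole right side then has Lipschitz constant $o(1)$ on such balls. The contraction mapping principle gives a solution of norm $O(\|E\|_{\mathcal W})$. Finally, apply Lemma 2.7 to $(\varphi+\xi,\psi+\zeta)$. ∎

## 3. The homogeneous structure on $S^3\times S^3$

Let $M_0$ be the set of pairs $(p,q)$ of unit quaternions. Let $a_i$ and $b_i$ be the components of $p^{-1}dp$ and $q^{-1}dq$ in the basis $\mathbf i,\mathbf j,\mathbf k$. The homogeneous solution of (1.1) is
$$\theta_i=\tfrac23(a_i+e^{2\pi i/3}b_i),\qquad\omega=\tfrac i2\sum\theta_i\wedge\bar\theta_i,\qquad\Omega=i\,\theta_1\wedge\theta_2\wedge\theta_3.$$
It has volume $v_0$ and is preserved by $(p,q)\mapsto(apc^{-1},bqc^{-1})$ for all unit quaternions $a,b,c$. We write $g_0$ for its metric, $\varphi_0$ for its 3-form, and $\psi_0=\Theta(\varphi_0)$.

### 3.1. Rigidity

**Lemma 3.1.** *With the trivial group, $(M_0,g_0)$ has a positive gap.*

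*Proof.* Since $\operatorname{Ric}=5g_0$, the eigenvalues on coclosed 1-forms are at least $10$, with equality only for Killing fields. It remains to show that $d^*d\beta=12\beta$ forces $\beta\in\mathbb R\omega$.

Such a $\beta$ is coclosed, and by (2.6) the form $t^3\beta$ is harmonic on the cone. Its $\Lambda^2_7$ component therefore corresponds to a harmonic, dilation invariant vector field $v$. The function $\operatorname{div}v$ is harmonic and dilation invariant, hence constant. Subtracting a multiple of $\omega$ from $\beta$, we may assume $\operatorname{div}v=0$.

Write $v^\flat=d(t^2h)+t^2a$, with $h$ a function and $a$ a 1-form on $M_0$. The equation $d^*dv^\flat=0$ gives $d^*da=10a$, so $a$ is Killing. Then $\operatorname{div}v=0$ gives $\Delta h=14h$. Now $M_0$ is a Riemannian quotient, with totally geodesic fibres, of a product of three 3-spheres of radius $\sqrt{2/3}$. Its eigenvalues on functions thus lie in $\frac32\mathbb Z$, and $h=0$.

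So $v$ is Killing and $\beta=\frac32v\lrcorner\operatorname{Re}\Omega+\beta_8$, with $\beta_8$ primitive of type $(1,1)$. Killing fields of $M_0$ preserve $\omega$ [MNS1, Corollary 3.2]. Hence $v\lrcorner\operatorname{Re}\Omega=-\frac13d(v\lrcorner\omega)$ is $L^2$-orthogonal to $\beta$, and $v=0$. Finally, Moroianu–Semmelmann [MS] proved that $M_0$ has no non-zero coclosed primitive $(1,1)$-form with eigenvalue $12$. ∎

### 3.2. Special Legendrian surfaces

The circle action $(p,q)\mapsto(pe^{\mathbf is},qe^{\mathbf is})$ is free, and all its orbits have length $\ell=4\pi/3$. Let $K$ be its unit generator and $\vartheta=K^\flat$. The quotient is $B=S^3\times S^2$, with coordinates
$$x=pq^{-1},\qquad n=p\,\mathbf i\,p^{-1}.$$
We write $L$ for the circle bundle $M_0\to B$. Its Euler class generates $H^2(B;\mathbb Z)$. The group $SO(4)$ acts on $B$ by $(x,n)\mapsto(axb^{-1},ana^{-1})$.

Call a surface $S\subset B$ *special Legendrian* if the basic forms $K\lrcorner\omega$ and $K\lrcorner\Omega$ pull back to zero on it. Equivalently, the horizontal lifts of its tangent planes are complex lines. This orients $S$. An oriented orthonormal coframe $e^1,e^2$ of $S$ determines orthonormal coordinates $y_1,y_2,y_3$ on the normal space in $B$ such that, at points over $S$,
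$$\omega=e^1\wedge e^2+\omega_1,\qquad\Omega=(e^1+ie^2)\wedge(\omega_2+i\omega_3),\qquad\omega_i=dy_i\wedge\vartheta+dy_j\wedge dy_k. \tag{3.2}$$
Here $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. In particular the normal bundle is associated with the frame bundle of $S$, and we give it the connection induced by the Levi-Civita connection of $S$.

**Lemma 3.3.** *Let $\Sigma$ be a closed special Legendrian surface preserved by a closed subgroup $\Gamma\subset SO(4)$. Suppose that $12$ is not an eigenvalue of $\Delta_\Sigma$ on $\Gamma$-invariant functions. Then*
$$Z\mapsto\big(\mathcal L_Z(K\lrcorner\omega)|_\Sigma,\ \mathcal L_Z(K\lrcorner\operatorname{Im}\Omega)|_\Sigma\big)$$
*is a bijection from $\Gamma$-invariant normal fields to $\Gamma$-invariant elements of $\Omega^1(\Sigma)\oplus\Omega^2(\Sigma)$.*

*Proof.* By (1.1), $d(K\lrcorner\omega)=-3K\lrcorner\operatorname{Re}\Omega$ and $d(K\lrcorner\operatorname{Im}\Omega)=4(K\lrcorner\omega)\wedge\omega$. For $Z=\sum z_i\partial_{y_i}$ put $z=z_2e^1-z_3e^2$. Cartan's formula and (3.2) show that the image of $Z$ is
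$$\big(3z-dz_1,\ (d^*z-4z_1)\operatorname{vol}_\Sigma\big).$$
Eliminating $z$ leaves the operator $\frac13(\Delta_\Sigma-12)$ acting on $z_1$. ∎

### 3.3. Spheres and an involution

For $x_0\in S^3$ consider the sphere $\{e^{sn}x=x_0\}\subset B$. On its lift $q=x_0^{-1}pe^{\mathbf is}$ we have $b_1=a_1$ and $b_2+ib_3=e^{-2is}(a_2+ia_3)$. So $K\lrcorner\omega$ vanishes there, and $K\lrcorner\Omega$ is a non-zero multiple of $(2\cos2s-1)\,a_2\wedge a_3$. We obtain special Legendrian spheres
$$\Sigma^\pm(x_0)=\{(x,n):e^{\pm\pi n/6}x=x_0\}.$$
They are round, with metric $\frac23(a_2^2+a_3^2)=\frac16|dn|^2$. The eigenfunctions with eigenvalue $12$ are therefore the linear functions of $n$.

Distinct spheres of the same sign are disjoint. The spheres $\Sigma^+(x_0)$ and $\Sigma^-(x_1)$ meet exactly when $x_0$ and $x_1$ are at distance $\pi/3$ in the unit sphere $S^3$.

Conjugation of $p$ and $q$ by $\mathbf j$ is an automorphism $\sigma$ of $M_0$ which reverses $K$. On $B$,
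$$\sigma(x,n)=(\mathbf jx\mathbf j^{-1},-\mathbf jn\mathbf j^{-1}),\qquad\sigma\,\Sigma^+(x_0)=\Sigma^-(\mathbf jx_0\mathbf j^{-1}).$$
Let $\mathcal C$ and $\mathcal C^\perp$ be the unit circles in $\langle1,\mathbf j\rangle$ and $\langle\mathbf i,\mathbf k\rangle$. The fixed set of $\sigma$ in $B$ is the torus $T=\mathcal C\times\mathcal C^\perp$. It is special Legendrian, because $K\lrcorner\omega$ and $K\lrcorner\Omega$ are $\sigma$-odd.

The map $\sigma$ preserves the orientations of special Legendrian surfaces and acts by $-1$ on $H_2(B)$. So every closed $\sigma$-invariant special Legendrian surface is null-homologous.

## 4. The gluing construction

### 4.1. The local models

For $m\in\{1,-2\}$ consider the Gibbons–Hawking hyperkähler triple
$$\omega_i=dy_i\wedge\vartheta+V\,dy_j\wedge dy_k,\qquad V=1+\frac{\epsilon m}{3r},\qquad d\vartheta=*dV,\qquad r=|y|. \tag{4.1}$$
It lives on a circle bundle with fibres of $\vartheta$-length $\epsilon\ell$. Changing $\epsilon$ only rescales the metric. We again write $K$ for the vertical field with $\vartheta(K)=1$. The following facts can be found in [AH] and [F2, §3].

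For $m=1$ the completion is the Taub–NUT space $X_1\cong\mathbb R^4$.

For $m=-2$ let $X_{-2}$ be the simply connected double cover of the Atiyah–Hitchin manifold. It is a plane bundle of degree $-4$ over $S^2$. Its end is identified $SO(3)$-equivariantly with the quotient of (4.1) by an involution $(y,\vartheta)\mapsto(-y,-\vartheta)$. The two triples agree up to terms decaying exponentially in $r/\epsilon$, with all derivatives. The deck transformation $\iota$ of $X_{-2}$ preserves the triple and commutes with $SO(3)$. It acts by $-1$ on $H_2(X_{-2})$ and as the half-turn of the circle on the end.

On both spaces the curvature is $O(r^{-3})$ when $\epsilon=1$, and there are Killing fields $Y_1,Y_2,Y_3$ rotating $y$ and the triple. The forms $\lambda_i=\frac12(Y_k\lrcorner\omega_j-Y_j\lrcorner\omega_k)$ are equivariant primitives of the $\omega_i$. In the model (4.1),
$$\lambda_i=y_i\vartheta+(V-\tfrac12)(y_j\,dy_k-y_k\,dy_j),\qquad\vartheta(Y_i)=(V-1)y_i. \tag{4.2}$$
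We extend $r/\epsilon$ to a fixed invariant non-negative function on $X_{-2}$, and on both spaces put $\rho=r+\epsilon$.

### 4.2. The manifolds $M_N$

Let $\Sigma\subset B$ be a closed, embedded, null-homologous special Legendrian surface, and let $\Gamma$ satisfy the hypotheses of Lemma 3.3. We treat two cases.

- **Case I.** Put $S=\Sigma$.
- **Case II.** Assume also that $\Sigma$ is $\sigma$-invariant and disjoint from $T$, and that $\Gamma$ commutes with $\sigma$ on $B$. Put $S=\Sigma\cup T$.

In Case I all mention of $\sigma$ and $T$ is to be ignored. Put $m=1$ on $\Sigma$ and $m=-2$ on $T$. Let $\hat S\subset M_0$ be the preimage of $S$ and let $r$ be the distance from $S$. The complement $B^\circ=B\setminus S$ is simply connected. We identify a tube $\{r<r_0\}$ with a normal disc bundle.

On the punctured tube, the vertical form $\frac m3*d(1/r)$ has a natural closed extension, a multiple of the global angular form. The extension differs from the vertical form by a function times $\operatorname{vol}_S$.

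Since $[\Sigma]=[T]=0$, there are classes in $H^2(B^\circ;\ell\mathbb Z)$ with the same periods on the linking spheres. They form a torsor under $H^2(B;\ell\mathbb Z)\cong\mathbb Z$. Both $\Gamma$ and $-\sigma^*$ act on it by translations, hence trivially by compactness. Fix one such class. By averaging, represent it by a $\Gamma$-invariant, $\sigma$-odd form $F$ which in the tube is the angular form above plus a locally constant multiple of $\operatorname{vol}_S$.

Let $Q$ be the circle bundle with curvature $F$, and put
$$\epsilon=1/N,\qquad P_N=L^N\otimes Q\longrightarrow B^\circ.$$
Normalise the connection form $\vartheta_\epsilon$ of $P_N$ so that the fibres have length $\epsilon\ell$. Then $d\vartheta_\epsilon=d\vartheta+\epsilon F$.

Elements of $\Gamma$ lift to $P_N$ preserving $\vartheta_\epsilon$, and $\sigma$ lifts reversing it. The lifts are unique up to rotation of the fibres. The lifts of $\sigma$ are involutions, as one sees over a linking sphere of $T$ by comparison with §4.1. Fix one, still denoted $\sigma$. Let $G$ be the group of lifts of elements of $\Gamma$ which commute with it. Since $\sigma$ inverts the circle, $G$ surjects onto $\Gamma$. It contains the half-turn $\iota$.

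In the tube, radial parallel transport identifies $L$ with the pull-back of $L|_S$. The pulled back connection is $\vartheta-a$, where $a$ is a smooth basic 1-form vanishing along $S$. On each normal fibre, $\vartheta_\epsilon-a$ is isomorphic to the connection in (4.1).

A frame of $T_xS$ together with such an isomorphism, compatible with the involutions if $x\in T$, is a point of a principal $H$-bundle over $S$. Over $\Sigma$ the group $H$ is the 2-torus generated by $Y_1$ and $K$. Over $T$ it is $SO(2)\times\{1,\iota\}$. In both cases it acts on $X_m$, and we let $\mathcal X\to S$ be the associated bundle.

The curvature of $\vartheta_\epsilon-a$ has no mixed component. Its horizontal transport therefore defines an $H$-connection, whose curvature is
$$\operatorname{vol}_S\otimes Y,\qquad Y=h_0Y_1+(h_1+\epsilon h_2)K. \tag{4.3}$$
The $h_i$ are fixed smooth functions on $S$, and $h_1=h_2=0$ on $T$.

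In Case I, let $M_N$ be the union of $P_N$ and $\{r<r_0\}\subset\mathcal X$. In Case II, attach $\mathcal X$ over $\Sigma$, divide by $\sigma$, and then attach $\mathcal X$ over $T$ in place of a neighbourhood of $T$. The result is a closed 6-manifold with an action of $G$.

**Theorem 4.4.** *For all large $N$, the manifold $M_N$ has a $G$-invariant nearly Kähler structure. Its volume is $(1+o(1))v_0/N$ in Case I and $(1+o(1))v_0/2N$ in Case II.*

The proof occupies the rest of this section and the next.

### 4.3. Uniform estimates

A tensor on $M_0\setminus\hat S$ will be called *invariant* if it is preserved by the circle, by $\sigma$ and by the lifts of $\Gamma$. Replacing $\vartheta$ by $\vartheta_\epsilon$ turns it into a tensor on $P_N$, which we denote by the same symbol. This operation commutes with $\Theta$, while the exterior derivative becomes
$$u\mapsto du+\epsilon F\wedge(K\lrcorner u). \tag{4.5}$$

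Fix $\Lambda$ large enough that the description of the ends applies, with $V\geq\frac12$, for $r\ge\Lambda\epsilon$. Let $\chi_\epsilon$ be a function of $r/\epsilon$ which is $0$ for $r\le\Lambda\epsilon$ and $1$ for $r\ge2\Lambda\epsilon$. Let $\chi(r)$ be a fixed cut-off function supported in the tube and equal to $1$ near $S$.

For small $\delta$ and $\epsilon\ll\delta$ define a metric $g^\delta$ on $M_N$ as follows. For $r\le\delta$ it is the submersion metric of $\mathcal X$. For $r\ge2\delta$ it is $g_0$. In between it is a convex combination of the two, with coefficients depending on $r/\delta$. These metrics are uniformly equivalent to one another.

Cover $M_N$ by finitely many charts of the following two kinds, making all choices independently of $N$.

- $U\times S^1$, where $U\subset\{r>r_0/2\}$ is a coordinate ball over which $L$ and $Q$ are trivialised. The *basic fields* of the chart are the coordinate fields of $U$ and $\epsilon K$.
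- $U\times\{r<r_0\}\subset U\times X_m$, where $U\subset S$ is a coordinate disc and the trivialisation comes from fixed choices for $TS$, $L$ and $Q$. The basic fields are the coordinate fields of $U$ and a fixed spanning set of fields on $X_m$. This set consists of the $Y_i$, an extension of $r\partial_r$, and finitely many compactly supported fields.

We write $u=O(\rho^a)$ on $M_N$ if, in each chart, $u$ and each iterated Lie derivative along the basic fields *of that chart* are bounded by $C\rho^a$, with $C$ independent of $\epsilon$. We never mix fields from different charts, since the transition functions oscillate with frequency $N$. On $M_0\setminus\hat S$ we define $O(r^a)$ in the same way, using all smooth fields tangent to $\hat S$.

In a chart of the second kind, the connection form of $\mathcal X$ is a combination of $Y_1$ and, over $\Sigma$, of $K$. Its coefficients are uniformly smooth on $U$. Hence the vertical forms $\omega_i$ and $\lambda_i$ are $O(1)$ and $O(\rho)$ respectively, and for $r\ge\Lambda\epsilon$ the forms $dy_i$ and $\vartheta_\epsilon$ are $O(1)$. Consequently, an invariant form which is $O(r^a)$ on $M_0\setminus\hat S$ is $O(\rho^a)$ on $\{r\ge\Lambda\epsilon\}\subset M_N$. Note that $F=O(r^{-2})$.

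Let $\mathcal W$ consist of the basic fields multiplied by cut-off functions subordinate to the charts. We take these functions to be pulled back from $B$, and near $S$ from $S$, and we require the interiors of the sets where they equal $1$ to cover.

**Lemma 4.6.** *We have $\sup|u|\le C\epsilon^{-3/2}\|u\|_{\mathcal W}$. If $u=O(\rho^a)$ with $a>-3/2$, then $\|u\|_{\mathcal W}\le C$.*

*Proof.* On the end of $X_m$ use $\log r$ and coordinates on the orbits of the $Y_i$. Use also a rotation invariant orthonormal coframe of (4.1). Every point of $M_N$ then lies in a unit coordinate box with the following properties. The basic fields span uniformly and have uniformly smooth coefficients. They act with uniformly smooth coefficients on a coframe which is uniformly equivalent to an orthonormal one. The normalised measure is comparable to $\rho^3$ times Lebesgue measure.

The first claim follows from the local elliptic estimate for the system $(\mathcal L_W^8)_W$, the Sobolev embedding, and $\rho\ge\epsilon$. The second holds because $r^{2a}$ is locally integrable on $\mathbb R^3$. ∎

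### 4.4. The approximate solution

We need the following form of the Poincaré lemma.

**Lemma 4.7.** *Let $u\in\mathcal A^k$ be smooth, invariant and $d_w$-closed on $M_0$, with $w\ne0$. If $u$ pulls back to zero on $\mathbb R_+\times\hat S$, then $u=d_w\Phi$ for a smooth invariant $\Phi=O(r)$. If $u$ vanishes at all points of $\hat S$, we can take $\Phi=O(r^2)$.*

*Proof.* The radial homotopy operator of the tube anticommutes with $\tau\wedge$, so it gives such a primitive $\Phi_1$ near $\hat S$. The remainder $u_1=u-d_w(\chi\Phi_1)$ vanishes near $\hat S$, and so does its primitive $u_1'/w$. ∎

Say that a family of forms $u$ on $M_N$ has *order $a$* if $u=O(\rho^a)$ and, for $r\ge2\Lambda\epsilon$,
$$u=u_0+\epsilon u_1+O(\epsilon^2r^{a-2}),$$
where $u_j=O(r^{a-j})$ are circle invariant forms on $M_0\setminus\hat S$ independent of $\epsilon$. We call $u_0$ the leading term. Orders add under products. By (4.1)–(4.3), the $\omega_i$ have order $0$, while the $\lambda_i$ and the function $\nu=\lambda_1(Y)$ have order $1$.

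**Lemma 4.8.** *There are $G$-invariant forms $\varphi_1,\psi_1$ on $M_N$ of order $0$, with leading terms $\varphi_0,\psi_0$, such that $d_3\varphi_1=0=d_4\psi_1$ and $\Theta(\varphi_1)-\psi_1$ has order $1$. Moreover $|g_{\varphi_1}-\tau^2-g^\delta|\le C\delta$ once $\epsilon$ is small, depending on $\delta$.*

*Proof.* The following forms are globally defined on $\mathcal X$:
$$\omega_X=\operatorname{vol}_S+\omega_1,\qquad\Omega_X=(e^1+ie^2)\wedge(\omega_2+i\omega_3),\qquad\Xi=(e^1+ie^2)\wedge(\lambda_2+i\lambda_3).$$
The first two form an $SU(3)$ structure inducing the submersion metric. Put $\varphi_X=\tau\wedge\omega_X+\operatorname{Re}\Omega_X$.

We have $d\lambda_1=\omega_1+\nu\operatorname{vol}_S$. We also have $d\Xi=-\Omega_X$, because the connection on $S$ is torsion-free and the curvature term has horizontal degree three. Define
$$\tilde\omega=\operatorname{vol}_S+d\lambda_1-3\operatorname{Re}\Xi,\qquad\tilde\gamma=-\operatorname{Im}\Omega_X+4\operatorname{vol}_S\wedge\lambda_1+2\lambda_1\wedge d\lambda_1.$$
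Then
$$\begin{aligned}\tfrac13d_3\tilde\omega-\varphi_X&=\tau\wedge(\nu\operatorname{vol}_S-3\operatorname{Re}\Xi),\\ \tfrac14d_4\tilde\gamma-\Theta(\varphi_X)&=\tau\wedge(4\operatorname{vol}_S\wedge\lambda_1+2\lambda_1\wedge d\lambda_1)+\nu\operatorname{vol}_S\wedge\omega_1.\end{aligned}$$
Both right sides have order $1$.

The leading terms $\tilde\omega_0,\tilde\gamma_0$ are given by the same formulas with $\epsilon=0$ and $V=1$, and they are smooth on the tube in $M_0$. By (3.2), the forms $\varphi_0-\frac13d_3(\chi\tilde\omega_0)$ and $\psi_0-\frac14d_4(\chi\tilde\gamma_0)$ vanish along $\hat S$. Let $\Phi_0,\Psi_0=O(r^2)$ be their primitives from Lemma 4.7. On $M_N$ put
$$\varphi_1=d_3(\tfrac13\chi\tilde\omega+\chi_\epsilon\Phi_0),\qquad\psi_1=d_4(\tfrac14\chi\tilde\gamma+\chi_\epsilon\Psi_0).$$

These have the required leading terms. By (4.5), the differences $\varphi_1-\varphi_X$ and $\psi_1-\Theta(\varphi_X)$ have order $1$ near $S$. The remaining claims follow from Taylor's formula for $\Theta$, applied at $\varphi_X$ near $S$ and at $\varphi_0$ away from $S$. ∎

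Since $\Theta(\varphi_0)=\psi_0$, for $r\ge2\Lambda\epsilon$ we have
$$\Theta(\varphi_1)-\psi_1=\epsilon e+O(\epsilon^2r^{-1}),\qquad e=O(1), \tag{4.9}$$
with $e$ invariant. The term $\epsilon e$ is too large for Proposition 2.8. We remove it by solving a linear problem on the fixed manifold $M_0$.

**Lemma 4.10.** *There are invariant forms $\Phi,\Psi=O(r^{3/4})$ and $f,\alpha=O(r^{-1/4})$, a constant $s$, and a smooth invariant $\beta_S\in\Omega^2(S)$ such that $\xi=d_3(\chi\beta_S+\Phi)$ and $\zeta=d_4\Psi$ satisfy, on $M_0\setminus\hat S$,*
$$e+D\Theta_{\varphi_0}(\xi)-\zeta=f\psi_0+\alpha\wedge\varphi_0+s\psi_0''. \tag{4.11}$$

*Proof.* By Lemmas 3.1 and 2.5 we can solve $*\xi+\zeta+s\psi_0''=e$ on $M_0$, with $\xi,\zeta$ invariant and $d_3\xi=0=d_4\zeta$. By (2.1), equation (4.11) then holds with $f=f(\xi)$ and $\alpha=\alpha(\xi)$.

Explicitly, $\xi=d_3(12-d^*d)^{-1}*(4e''-4s\psi_0''-de')$. The inverse equals $1/12$ on closed forms and $(12-\Delta)^{-1}$ on coexact forms orthogonal to $\omega$. Since $*de'$ is coexact, $\xi$ and $\zeta$ are obtained from $e$ by pseudodifferential operators of order $0$. Applying $d_w^*(\Delta+w^2)^{-1}$, with $w=3,4$, gives primitives obtained from $e$ by operators of order $-1$.

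Commuting with a Lie derivative preserves this order. Also, all iterated derivatives of $e$ along fields tangent to $\hat S$ are bounded. Hence the primitives and all their tangential derivatives lie in $L^{24}_1\subset C^{0,3/4}$. In particular their values along $\hat S$ are smooth. Subtracting smooth invariant extensions of these values leaves forms which are $O(r^{3/4})$. Therefore $f,\alpha=O(r^{-1/4})$, and
$$\xi=d_3\big(\beta+O(r^{3/4})\big),\qquad\zeta=d_4\big(\gamma+O(r^{3/4})\big)$$
for smooth invariant $\beta\in\Omega^2(M_0)$ and $\gamma\in\Omega^3(M_0)$.

Now keep $f,\alpha,s$ fixed. For a smooth invariant vector field $Z$, equation (4.11) is unchanged if we add $(\mathcal L_Z\varphi_0,\mathcal L_Z\psi_0)$ to $(\xi,\zeta)$. This adds $(\frac13\mathcal L_Z\omega,-\frac14\mathcal L_Z\operatorname{Im}\Omega)$ to $(\beta,\gamma)$. By Lemma 3.3 we can arrange that $K\lrcorner\beta$ and $K\lrcorner\gamma$ pull back to zero on $\Sigma$. The required normal field is $\sigma$-invariant by uniqueness. On $T$ the two forms pull back to zero because they are $\sigma$-odd.

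The pull-backs of $\beta$ and $\gamma$ to $\hat S$ are now basic. The first is a 2-form $\beta_S$ on $S$, and the second vanishes for degree reasons. Apply Lemma 4.7 to $d_3(\beta-\chi\beta_S)$ and $d_4\gamma$. ∎

On $M_N$ we finally set
$$\varphi=\varphi_1+\epsilon\,d_3(\chi\beta_S+\chi_\epsilon\Phi),\qquad\psi=\psi_1+\epsilon\,d_4(\chi_\epsilon\Psi),\qquad(f_0,\alpha_0,s_0)=\epsilon\,(\chi_\epsilon f,\chi_\epsilon\alpha,s).$$

**Proposition 4.12.** *These data satisfy (b), (c) and (d) of Proposition 2.8, with $\|E\|_{\mathcal W}\le C\epsilon^2$. Moreover $\varphi-\varphi_1=O(\epsilon^{3/4})$.*

*Proof.* All the correction terms are $O(\epsilon\rho^{-1/4})$. With Lemma 4.6, this gives (b), (c) and the last statement.

Suppose $r\ge2\Lambda\epsilon$. By (4.5),
$$\varphi-\varphi_1=\epsilon\xi+O(\epsilon^2r^{-5/4}),\qquad\psi-\psi_1=\epsilon\zeta+O(\epsilon^2r^{-5/4}).$$
Also $\varphi_1-\varphi_0$ and $\psi_1-\psi_0$ are $O(\epsilon/r)$. By (4.9) and (4.11) the terms of $E$ linear in $\epsilon$ cancel, leaving $E=O(\epsilon^2r^{-5/4})$.

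For $r\le2\Lambda\epsilon$, Lemma 4.8 gives $E=O(\epsilon^{3/4})$. So $E=O(\epsilon^2\rho^{-5/4})$ everywhere, and Lemma 4.6 applies. ∎

## 5. The spectrum of the collapsing metrics

We now show that the relevant eigenvalues of $g^\delta$ come, in the limit, from $M_0$ or from $\Sigma$. Write $D=d+d^*$.

### 5.1. Forms on the fibres

We use the following results of Hitchin [H, §4.2]. The $L^2$ harmonic forms on $X_1$ are the multiples of the 2-form $dK^\flat$. On $X_{-2}$ they form a line on which $\iota$ acts by $-1$.

Let $\kappa$ be $dK^\flat$ normalised to have unit norm on $X_1$. Fix an $H$-invariant compactly supported 2-form $\kappa_c$ with $\langle\kappa,\kappa_c\rangle=1$. As $\epsilon$ varies, rescale both so as to keep their norms constant.

**Lemma 5.1.** *Compactly supported forms $u$ on $X_1$ satisfy*
$$\|\rho^{-1}(u-\langle u,\kappa_c\rangle\kappa)\|\le C\|Du\|.$$
*Compactly supported $\iota$-invariant forms on $X_{-2}$ satisfy $\|\rho^{-1}u\|\le C\|Du\|$. The constant is independent of $\epsilon$.*

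*Proof.* By scaling take $\epsilon=1$. Let $\mathcal H$ be the completion of the compactly supported forms in the norm $\|\nabla u\|$. By Hardy's inequality this norm controls $\|\rho^{-1}u\|$. The Weitzenböck formula gives
$$\|\nabla u\|^2\le\|Du\|^2+C\|\rho^{-3/2}u\|^2,$$
and the last term is compact on $\mathcal H$. So $D:\mathcal H\to L^2$ has closed range and finite-dimensional kernel. By Hitchin's results it suffices to prove that this kernel lies in $L^2$.

The homogeneous components of an element $u$ of the kernel are closed and coclosed. On a hyperkähler 4-manifold the curvature term in the Weitzenböck formula acts only on anti-self-dual 2-forms, so $u$ is such a form.

On the end, or on its double cover, let $\bar u$ be the average of $u$ over the circle. Since $\mathcal L_Ku\in L^2$, we have $u-\bar u\in L^2$. As $\bar u$ is closed, $K\lrcorner\bar u=dh$ for a function $h$ on an exterior domain in $\mathbb R^3$. Up to exponentially decaying terms, anti-self-duality gives $\bar u=\vartheta\wedge dh+V*dh$. The equation $d\bar u=0$ then says that $\Delta_{\mathbb R^3}(Vh)$ decays exponentially.

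The condition $\rho^{-1}dh\in L^2$ excludes growing harmonic terms in $Vh$. Hence $dh=O(r^{-2})$ and $u\in L^2$. ∎

### 5.2. The gap

**Proposition 5.2.** *There is $c>0$ such that, for every small $\delta$, the triple $(M_N,g^\delta,G)$ has gap $c$ for all sufficiently large $N$.*

*Proof.* Let $g_0^\delta$ be the metric on $M_0$ defined in the same way as $g^\delta$, with $V=1$. It is smooth and $|g_0^\delta-g_0|\le C\delta$. The positive eigenvalues of $d^*d$ depend continuously on the metric in $C^0$ [D]. By Lemma 3.1 we can therefore choose $c$ so that $g_0^\delta$ has gap $c$ for all small $\delta$. We also require $[12-c,12+c]$ to contain no eigenvalue of $\Delta_\Sigma$ on $\Gamma$-invariant functions.

Fix $\delta$. In this proof we multiply the measures on $M_N$ and on the fibres of $\mathcal X$ by $\epsilon^{-1}$. In Case II we work on the double cover away from $T$, which changes inner products by a constant factor. Consider a sequence of $G$-invariant forms $u$ with $\|u\|+\|Du\|$ bounded as $N\to\infty$. We associate to a subsequence a limit $(u_\infty,b)$, consisting of a form on $M_0$ and a form on $\Sigma$.

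*Away from $S$.* Over compact subsets of $B^\circ$ the curvature is bounded, so $\|\nabla u\|$ is locally bounded. The part of $u$ with zero average on the circles is thus $O(\epsilon)$ in $L^2_{loc}$. By Rellich's theorem on $B^\circ$, the averaged part subconverges in $L^2_{loc}$ to a circle invariant form $u_\infty\in L^2(M_0)$.

*Near $S$.* On $\mathcal X$ decompose $d=d_V+d_H+R$ by bidegree. Here $R=\pm\operatorname{vol}_S\wedge\,Y\lrcorner$ is bounded on the tube, by (4.3). The structure group acts by isometries, so $D_V=d_V+d_V^*$ and $D_H=d_H+d_H^*$ anticommute. Let $\chi_\delta$ be a cut-off function supported in $\{r<\delta\}$ and equal to $1$ for $r\le\delta/2$. Then
$$\|D_V(\chi_\delta u)\|^2+\|D_H(\chi_\delta u)\|^2=\|(D_V+D_H)(\chi_\delta u)\|^2\le C.$$

Let $b_\epsilon\in\Omega^*(\Sigma)$ be the fibrewise inner product of $u$ with $\kappa_c$. This operation is bounded in $L^2$ and intertwines $D_H$ with $D_\Sigma$. So $b_\epsilon$ is bounded in $L^2_1(\Sigma)$, and it subconverges in $L^2$ to a $\Gamma$-invariant form $b$. Put $b_\epsilon=0$ on $T$. Since $\iota\in G$, Lemma 5.1 applies on every fibre, and gives
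$$\|u-b_\epsilon\wedge\kappa\|_{L^2(r<r_1)}\le C(r_1+\epsilon)\qquad\text{for }r_1\le\delta/2. \tag{5.3}$$
The mass of $\kappa$ concentrates at $r=0$. So no mass is lost in the limit: for two such sequences $u,\tilde u$,
$$\langle u,\tilde u\rangle\longrightarrow\langle u_\infty,\tilde u_\infty\rangle+\langle b,\tilde b\rangle. \tag{5.4}$$

*The limit equations.* Suppose that $\|D^2u\|$ is also bounded. We claim that the limit of $Du$ is $(Du_\infty,D_\Sigma b)$.

For the first component this is clear away from $\hat S$. It holds weakly across $\hat S$ as well, because a submanifold of codimension three admits cut-off functions with gradients tending to zero in $L^2$.

For the second component, test against $\chi_\delta\,b_1\wedge\kappa$ with $b_1$ smooth on $\Sigma$. In $L^2$,
$$D(\chi_\delta b_1\wedge\kappa)=\chi_\delta(D_\Sigma b_1)\wedge\kappa+\chi_\delta(R+R^*)(b_1\wedge\kappa)+o(1).$$
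The middle term is bounded pointwise by $C|\kappa|$ and has odd vertical degree, so it is orthogonal to $b_\epsilon\wedge\kappa$. By (5.3) its inner product with $u$ tends to zero. This proves the claim.

*Conclusion.* Suppose the gap condition fails in degree $k\le2$ for infinitely many $N$. Take one more orthonormal coclosed eigenform than Definition 2.4 allows. By (5.4) and the claim, their limits are orthonormal pairs $(u_\infty,b)$ of eigenforms, with eigenvalues in the same closed interval. Each $u_\infty$ is coclosed, since $Du$ has pure degree $k+1$.

The form $b$ has degree $k-2$. It therefore vanishes for $k<2$, and it vanishes for $k=2$ by the choice of $c$. The forms $u_\infty$ then contradict the gap of $g_0^\delta$. ∎

*Proof of Theorem 4.4.* Take $c$ from Proposition 5.2 and the corresponding $\eta_0$ from Section 2. Fix $\delta$ small compared with $\eta_0$. Lemma 4.8 and Propositions 4.12 and 5.2 verify all hypotheses of Proposition 2.8 with $g=g^\delta$. Lemma 2.3 then gives the nearly Kähler structure, which is $G$-invariant by construction.

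For every small $\delta'$, the metric of the solution is eventually within $C\delta'$ of $\tau^2+g^{\delta'}$. The volume statement thus follows from Lemma 2.3. ∎

## 6. Nearly Kähler structures on $S^6$

It remains to choose $\Sigma$ and to identify $M_N$.

### 6.1. The product $S^2\times S^4$

Take $\Sigma=\Sigma^+(\mathbf i)\cup\Sigma^-(-\mathbf i)$. By §3.3 it is embedded, $\sigma$-invariant and null-homologous. Let $\Gamma\cong SO(3)$ be the stabiliser of $\mathbf i$. It fixes no non-zero linear function of $n$, so Case I of Theorem 4.4 applies.

*Proof of part 2 of the Theorem.* Each sphere is a graph over $n\in S^2$, so $n:M_N\to S^2$ is a submersion. A fibre is a degree one circle bundle over a twice punctured $S^3$, completed by two points. It is therefore $S^4$.

So $M_N$ is simply connected and has the homology of $S^2\times S^4$. The generator $u$ of $H^2$ is dual to the fibre, whence $u^3=0$ and $p_1u=0$. The manifold is spin, since it has an $SU(3)$ structure. By Wall's classification [W], these invariants show that $M_N$ is diffeomorphic to $S^2\times S^4$. ∎

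### 6.2. Configurations of spheres

Fix $k\ge1$. Let $\mathcal P\subset S^3$ be the union of a regular $k_1$-gon in $\mathcal C^\perp$ and a regular $k_2$-gon in $\mathcal C$, where
$$(k_1,k_2)=\begin{cases}(k,0)&\text{if }3\nmid k,\\(0,k)&\text{if }k\equiv3\pmod 6,\\(k-2,2)&\text{if }6\mid k.\end{cases}$$
For $k=1$ take $\mathcal P=\{\mathbf i\}$. Let $\Sigma$ be the union of the spheres $\Sigma^+(x)$, $x\in\mathcal P$, and their images under $\sigma$.

Conjugation by $\mathbf j$ is the identity on $\mathcal C$ and $-1$ on $\mathcal C^\perp$. No two vertices on $\mathcal C^\perp$ are at distance $2\pi/3$, no two on $\mathcal C$ are at distance $\pi/3$, and the two circles are at distance $\pi/2$. So the $2k$ spheres are disjoint. They also miss $T$, since a sphere meeting $T$ would meet its image under $\sigma$.

The centraliser of $\sigma$ in $SO(4)$ is $S(O(2)\times O(2))$. Let $\Gamma$ be the subgroup preserving $\mathcal P$. The stabiliser of a vertex $x$ contains the half-turn of the plane not containing $x$, and also a product of one reflection in each plane. It therefore fixes no non-zero vector of $T_xS^3$, or equivalently no non-zero linear function of $n$. Thus Case II of Theorem 4.4 applies.

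Let $U\subset M_N$ be a closed tube over $T$, with fibre a truncated $X_{-2}$. Let $M'$ be the closure of its complement. The $H$-bundle over $T$ is the product of the trivial frame bundle and a double cover. Write $h\in H^1(T;\mathbb Z_2)$ for the class of this cover.

Replacing $N$ by $N+1$ adds to $h$ the class $h_L$ of the double cover $\operatorname{Fix}(\sigma,M_0)=\mathcal C\times\mathcal C\to T$. This cover is connected and is trivial over $\mathcal C\times\{\mathrm{pt}\}$, so
$$h_L\ne0,\qquad h_L(\mathcal C\times\{\mathrm{pt}\})=0. \tag{6.1}$$
In particular $h\neq0$ for infinitely many $N$.

**Lemma 6.2.** *The manifold $M_N$ is simply connected, with Euler characteristic $2k$. If $h\ne0$, then $H_2(M_N;\mathbb Z[\frac12])$ is free of rank $k-1$ and $b_3(M_N)=0$.*

*Proof.* The bundle $P_N$ has degree $\pm1$ on a sphere and a simply connected base, so it is simply connected. Removing from $M'$ the $k$ spheres, which have codimension four, leaves $P_N/\sigma$ up to homotopy. So $\pi_1(M')=\mathbb Z_2$, generated by a loop in a fibre of $\partial U\to T$. This group surjects onto $\pi_1(M_N)$, and its generator dies in $X_{-2}$. Only the $k$ spheres contribute to the Euler characteristic.

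Consider the exact sequence
$$H_3(B)\to H_0(S)\to H_2(B^\circ)\to H_2(B)\to0.$$
It shows that $H_2(B^\circ)$ is generated by a lift $s_0$ of the generator of $H_2(B)$ and by the linking spheres $s_T,s_1^\pm,\dots,s_k^\pm$. The only relation is $\sum(s_i^+-s_i^-)=0$.

The involution reverses the orientation of $B$, so $\sigma s_T=-s_T$ and $\sigma s_i^\pm=-s_i^\mp$. It also acts by $-1$ on $H_2(B)$. Over $\mathbb Z[\frac12]$ the invariant part of $H_2(B^\circ)$ is therefore free of rank $k-1$. Now $H_2(P_N)$ is the kernel of the Euler class, and this class is $\sigma$-odd. So $H_2(M';\mathbb Z[\frac12])$ is that same invariant part.

If $h\neq0$, the local system $H_2(X_{-2};\mathbb Z[\frac12])$ on $T$ has monodromy $-1$ along some loop, and its homology vanishes. With these coefficients, both $U$ and $\partial U$ then have the homology of $T$ in degrees at most two. The Mayer–Vietoris sequence gives the claim about $H_2$. Finally, $2k=2+2b_2-b_3$ gives $b_3=0$. ∎

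Part 3 of the Theorem follows by taking $k=b+1$, since the volumes tend to zero.

### 6.3. The case $k=1$

*Proof of part 1 of the Theorem.* Take $k=1$. All cohomology in this proof has $\mathbb Z_2$ coefficients.

Put $A=B^\circ/\sigma$, and let $w$ generate $H^1(A)$. Let $e_P,e_L\in H^2(A)$ be the mod 2 Euler classes of the circle bundles $\pi:P_N/\sigma\to A$ and $L/\sigma\to A$. The boundary of the tube around $T$ in $A$ is $T\times\mathbb{RP}^2$. Over $\mathbb{RP}^2$ the total space of $\pi$ is the lens space $L(4,1)$, so the associated plane bundle has $w_1=w$ and $w_2=w^2$. Twisting by $h$, and arguing in the same way for $L$, we find
$$e_P=w^2+hw,\qquad e_L=h_Lw\qquad\text{on }T\times\mathbb{RP}^2. \tag{6.3}$$

*Step 1: $h$ and $h_L$ are linearly independent.* The sphere $S^3\times\{\mathbf i\}\subset B$ is $\sigma$-invariant. It meets $T$ in $\mathcal C\times\{\mathbf i\}$, and it meets each component of $\Sigma$ transversally in one point. Remove neighbourhoods of these intersections and divide by $\sigma$. The result is a 3-manifold in $A$ whose boundary consists of a torus $\mathcal C\times\mathbb{RP}^1$ and one linking sphere of $\Sigma$.

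Hence $e_P$ is non-zero on that torus. By (6.3), $h(\mathcal C\times\{\mathbf i\})=1$. With (6.1) this proves the claim, for every $N$.

*Step 2: classes on $M'$.* The kernel of $H^2(A)\to H^2(B^\circ)$ is spanned by $w^2$. The image annihilates $s_T$, which doubly covers $\mathbb{RP}^2$. The classes $s_T,s_1^+,s_0$ form a basis of $H_2(B^\circ)$, and
$$e_P(s_1^+)=1,\qquad e_L(s_1^+)=0,\qquad e_L(s_0)=1.$$
So $w^2,e_L,e_P$ span $H^2(A)$.

The product $we_P$ is non-zero, because it restricts to $hw^2$. By the Gysin sequence, every class in $H^2(M')=H^2(P_N/\sigma)$ therefore has the form $\pi^*(aw^2+be_L)$, with $a,b\in\mathbb Z_2$.

*Step 3: $H^2(M_N)=0$.* Let $u\in H^2(M_N)$, and write $u|_{M'}$ as in Step 2. By (6.3),
$$u|_{\partial U}=\pi^*\big((ah+bh_L)w\big).$$
This vanishes on the fibre $L(4,1)$. The map $H^2(X_{-2})\to H^2(L(4,1))$ is injective, so $u$ vanishes on the fibres of $U$. Since $U$ retracts to a 2-sphere bundle over $T$, the class $u|_U$ is pulled back from some $u_T\in H^2(T)$.

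Then $(ah+bh_L)w+u_T$ lies in the kernel of $\pi^*$ on $T\times\mathbb{RP}^2$, which is spanned by $w^2+hw$. This forces $u_T=0$ and $ah+bh_L=0$. By Step 1, $a=b=0$.

Thus $u$ vanishes on both $U$ and $M'$. The group $H^1(\partial U)$ is spanned by $H^1(T)$ and $w$, so $H^1(U)\oplus H^1(M')$ surjects onto it. The Mayer–Vietoris sequence gives $u=0$.

*Step 4: conclusion.* By Step 1 and Lemma 6.2, $H_2(M_N;\mathbb Z)$ is a finite 2-group. By Step 3 it is trivial. As $M_N$ is simply connected and $b_3=0$, Poincaré duality shows that it is a homotopy sphere. It is therefore diffeomorphic to $S^6$ [Sm], [KM]. For every large $N$, Theorem 4.4 gives it a nearly Kähler structure of volume $(1+o(1))v_0/2N$. ∎
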